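\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\C{\mathbb{C}}
\def\T{\mathbb{T}}\def\F{\mathbb{F}}\def\E{\mathbb{E}}
\def\K{\mathcal{K}}\def\HH{\mathbf{H}}\def\mc{\mathcal}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{The exact order of magnitude for Parsell--Vinogradov systems in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to constant factors, the number of solutions of the two dimensional Parsell--Vinogradov system of each degree $k\ge3$, in any number of variables. In particular there is no loss, not even a logarithmic one, at the critical exponent. The main step is square root cancellation on the minor arcs for a moment above the critical one.
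\end{abstract}

\section{Introduction and main results}

For $d,s\ge1$ and $k\ge2$, let $J_{s,d,k}(N)$ count the solutions of the Parsell--Vinogradov system
$$
x_1^i+\dots+x_s^i=y_1^i+\dots+y_s^i,\qquad 1\le |i|\le k,
$$
with $x_j,y_j\in[N]^d$. Here $[N]=\{1,\dots,N\}$ and $i$ runs over multi-indices. We work in dimension $d=2$, where the number of equations and the sum of their degrees are
$$
n=\frac{k(k+3)}2,\qquad \K=\frac{k(k+1)(k+2)}3 .
$$

\begin{thm}[Parsell, Prendiville and Wooley \cite{PPW}]\label{lower}
We have $J_{s,2,k}(N)\gtrsim_{s,k}N^{2s}+N^{4s-\K}$.
\end{thm}

The two regimes meet at the critical exponent $2s=\K$, which equals $20$ for the cubic system. Decoupling has produced upper bounds with the same exponents.

\begin{thm}\label{known}
For $k\ge2$, $s\ge1$ and $\epsilon>0$ we have $J_{s,2,k}(N)\lesssim_{s,k,\epsilon}N^\epsilon(N^{2s}+N^{4s-\K})$.
\end{thm}

This is due to Bourgain and Demeter \cite{BD} for $k=2$, to Bourgain, Demeter and Guo \cite[Theorem 1.5]{BDGuo} for $k=3$, and to Guo and Zhang \cite{GZ} in general. The last paper covers all $d$, and was extended to further systems by Guo and Zorin-Kranich \cite{GZK}. The proofs build on the work of Bourgain, Demeter and Guth \cite{BDGuth} in dimension one.

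For large $s$ the circle method removes the factor $N^\epsilon$, see \cite[Theorem 1.5]{PPW}. That argument cannot reach the critical exponent, where the minor arcs carry the diagonal solutions and are not negligible. Most of the progress on the loss at a critical exponent concerns the parabola. There the high-low method of Guth, Maldague and Wang \cite{GMW}, in the $p$-adic form of Guo, Li and Yung \cite{GLY}, has recently led to the sharp logarithmic loss \cite{DFGGL,LY}. For a quantitative improvement in the case of the twisted cubic, see \cite{Sch}.

We show that in two dimensions, from degree three on, nothing is lost. For $\alpha\in\T^n=(\R/\Z)^n$ write $\alpha(z)=\sum_{1\le|i|\le k}\alpha_iz^i$, and let $e(t)=e^{2\pi it}$.

\begin{thm}\label{main}
Let $k\ge3$. For every $s\ge1$,
\begin{equation}\label{count}
J_{s,2,k}(N)\sim_{s,k}N^{2s}+N^{4s-\K},
\end{equation}
where $\sim$ means comparability up to constants. In particular $J_{10,2,3}(N)\lesssim N^{20}$. More generally, for $2\le q\le\infty$ and all complex coefficients $a_z$,
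\begin{equation}\label{discrete}
\Big\|\sum_{z\in[N]^2}a_ze(\alpha(z))\Big\|_{L^q(\T^n)}\lesssim_k\big(N^{1-\frac2q}+N^{2-\frac{\K+2}q}\big)\|a\|_{l^q}.
\end{equation}
\end{thm}

For $k=3$ and $q=20$, \eqref{discrete} is the exponential sum form of the $l^{20}L^{20}$ decoupling of \cite{BDGuo}, with $\epsilon=0$. The hypothesis $k\ge3$ is necessary, since $J_{4,2,2}(N)/N^8\to\infty$; see the end of the Appendix.

By Cauchy--Schwarz, \eqref{count} also shows that sums of $\K/2$ vectors $(z^i)_{1\le|i|\le k}$, with $z\in[N]^2$, take $\gtrsim N^{\K}$ different values. This is a positive proportion of the box that contains them, and fewer summands cannot achieve it.

Theorem \ref{main} comes from an estimate that goes beyond the critical exponent. For finite $\Omega\subset\Z^2$ put $f_\Omega(\alpha)=\sum_{z\in\Omega}e(\alpha(z))$, and let $f_N=f_{[N]^2}$.

\begin{thm}\label{beyond}
For each $k\ge3$ there are $\eta,\epsilon_0>0$ such that
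\begin{align}
\int_{|f_N|\le N^{2-\eta}}|f_N|^{\K+\epsilon_0}&\lesssim_k N^{\K+\epsilon_0},\label{minor}\\
\int_{|f_N|> N^{2-\eta}}|f_N|^{\K-\frac14}&\lesssim_k N^{\K-\frac12}.\label{major}
\end{align}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
H\"older's inequality in \eqref{minor} and the bound $|f_N|\le N^2$ in \eqref{major} give $J_{\K/2,2,k}(N)\lesssim N^\K$. By translation invariance, the number of these solutions in which one of the $\K$ variables is prescribed is at most $N^{-2}J_{\K/2,2,k}(2N)\lesssim N^{\K-2}$. Expand the $\K$-th power of the left side of \eqref{discrete}, and apply the inequality of arithmetic and geometric means to each product of coefficients. This proves \eqref{discrete} for $q=\K$. Interpolation with $q=2$ and $q=\infty$ gives the other cases. Finally take $a_z=1$ and use Theorem \ref{lower}.
\end{proof}

The estimate \eqref{major} is a major arc computation, and we leave it for the Appendix. The proof of \eqref{minor} uses congruences modulo powers of one fixed large prime $p$, and has two new ingredients.

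The first is an inverse theorem for decoupling, Proposition \ref{inverse}. It implies that if \eqref{minor} fails, then a fixed fraction of the integral comes from \emph{peaks}, where the sums over residue classes interfere almost constructively.

The second is Proposition \ref{inflate}, which says that a peak on a typical sublattice extends to a larger lattice with essentially the same relative height. Here we need two dimensions: the sublattices of a given index point in many directions, and they overlap enough for the local phases to be glued together. The gluing is an analogue for phases of the low degree test of Arora and Sudan \cite{AS}. Its use was suggested by the relative property (T) of $SL_2(\Z)\ltimes\Z^2$, and by the passage from local to global polynomial phases in \cite{MRTTZ}.

Our iteration therefore runs towards larger $N$. In Section \ref{sec-final} we show that once the constant in \eqref{minor} is large, it must grow faster than Theorem \ref{known} permits.

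We do not obtain an asymptotic formula for $2s\le\K$, and we do not remove the $\epsilon$ from the decoupling inequality for general functions on $\R^n$. The dimensions $d=1$ and $d\ge3$ are not treated. The first has no counterpart of Proposition \ref{inflate}, while in the second the solutions on lower dimensional subspaces create further critical exponents.

\section{Notation}

We fix $k\ge3$. Implicit constants depend only on $k$ and on any parameters shown as subscripts. We write $|A|$ for cardinality or Haar measure, and $\E$ for averages. Set
$$
q=\K+\epsilon_0,\qquad r=\K-\tfrac14,\qquad n_l=\tfrac{l(l+3)}2,
$$
with $0<\epsilon_0\le1$ to be chosen. Note that $\K=\sum_{l=0}^{k-1}(n-n_l)=\sum_{j=1}^kj(j+1)$.

Outside the Appendix, $p>2k$ is a prime. Let $\T_p=\Q_p/\Z_p=\Z[1/p]/\Z\subset\R/\Z$, a divisible $\Z_p$-module. For $x\in\T_p^l$, $\|x\|$ is the order of $x$. Let $\mc P=\T_p^n\subset\T^n$ be the group of polynomials of degree at most $k$ on $\Z_p^2$ with coefficients in $\T_p$, modulo constants. Put $B_j=\{P:\|P\|\le p^j\}$, and let $\mc L_j$ consist of the linear forms in $B_j$.

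A \emph{box} is the image $\tau$ of an injective affine map $\varphi:\Z_p^2\to\Z_p^2$. The map $P\mapsto P\circ\varphi$ is onto $\mc P$. We denote its kernel by $\tau^*$ and put $\|P\|_\tau=\|P\circ\varphi\|$. Computing a determinant gives
$$
|\tau^*|=|\tau|^{-\K/2}.
$$
The cosets of $p^j\Z_p^2$ are called \emph{squares}, and $\mc Q_j$ is their collection. For $\theta\in\mc Q_j$ and $t\in\theta$, the group $\theta^*$ is generated by the polynomials $p^{-j|i|}(z-t)^i$. Thus $B_j\subset\theta^*\subset B_{kj}$.

For locally constant $g:\Z_p^2\to\C$ define
$$
E_\tau g(P)=\int_\tau g\,e(P),\qquad F_\tau(P)=|\tau|^{-1}E_\tau g(P),\qquad Eg=E_{\Z_p^2}g.
$$
The modulus $|E_\tau g|$ is constant on cosets of $\tau^*$. If $\theta\in\mc Q_j$ and $j'\ge j$, orthogonality gives
\begin{equation}\label{orth}
\E_{Q\in\mc L_{j'}}|E_\theta g(P+Q)|^2=\E_{Q\in B_{j'}}|E_\theta g(P+Q)|^2=\sum_{\theta'\in\mc Q_{j'},\,\theta'\subset\theta}|E_{\theta'}g(P)|^2 .
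\end{equation}
Weyl sums have this form on each coset $\alpha+B_J$. Indeed,
\begin{equation}\label{link}
g=p^{2J}\sum_{\theta\in\mc Q_J}f_{\Omega\cap\theta}(\alpha)1_\theta\quad\text{satisfies}\quad E_\tau g(P)=f_{\Omega\cap\tau}(\alpha+P)
\end{equation}
for $P\in B_J$ and for every union $\tau$ of squares from $\mc Q_J$.

We will use Hua's bound for polynomials of degree at most $k$ in one or two variables,
\begin{equation}\label{hua}
\Big|\int e(P)\Big|\lesssim\|P\|^{-1/k}.
\end{equation}
For one variable see \cite[Theorem 7.1]{Vau}. For two, integrate along a direction in which the leading form of $\|P\|\cdot P$ modulo $p$ does not vanish.

\begin{lem}\label{few}
If $\|g\|_2\le1$ and $0<\beta<1$, then $|\int g\,e(P)|\ge\beta$ for at most $O(\beta^{-O(1)})$ polynomials $P$. This holds in one or two variables.
\end{lem}
\begin{proof}
Suppose that $l$ of these polynomials have pairwise differences of order greater than $C\beta^{-2k}$. Cauchy--Schwarz and \eqref{hua} give $l^2\beta^2\le l+l^2\beta^2/2$, so $l\le2\beta^{-2}$. At most $(C\beta^{-2k})^n$ polynomials have order at most $C\beta^{-2k}$.
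\end{proof}

In Section \ref{sec-inverse}, logarithms and Shannon entropies $\HH$ are taken to base $p$. We will often use the Gibbs inequality
\begin{equation}\label{gibbs}
\E\log w(Y)+\HH(Y)\le\log\sum_yw(y).
\end{equation}

\section{Affine rescaling}

Let $\eta$ be the constant in \eqref{major}. Put $\kappa=\eta/(100nk)$ and assume $\epsilon_0\le\kappa/2$. Write
$$
f_N^\flat=f_N1_{|f_N|\le N^{2-\eta}},\qquad D(N)=1+\max_{N'\le N}(N')^{-q}\|f^\flat_{N'}\|_q^q,
$$
the maximum being over positive integers. Our goal \eqref{minor} is the boundedness of $D$. Theorem \ref{known} gives
\begin{equation}\label{apriori}
D(N)\lesssim_\epsilon N^{(1-\eta)\epsilon_0+\epsilon},\qquad \|f_N\|_q^q\lesssim_{\epsilon_0}N^{q+2\epsilon_0}.
\end{equation}
We will choose $\epsilon_0$ in terms of $k$ alone, so we drop it from the subscripts.

A \emph{copy} of $[N']^2$ is its image under an injective affine map $\varphi:\Z^2\to\Z^2$. A \emph{piece of size $N'$} is the intersection of a parallelogram with a copy of $[\lfloor N'\rfloor]^2$.

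The map $\alpha\mapsto\alpha\circ\varphi$ is a surjective endomorphism of $\T^n$, so it preserves measure. Thus the modulus of the Weyl sum over a copy has the same distribution as $|f_{N'}|$. Restricting the sum to a parallelogram is a Fourier multiplier in the two linear coefficients of $\alpha$. By M. Riesz's theorem for half planes, it is bounded on $L^r$ and $L^q$, uniformly in the parallelogram. In particular, the second bound in \eqref{apriori} holds for all pieces of size $N$.

\begin{lem}\label{rescale}
Let $N$ be large and $\mu=N^{-(1-\eta)\K}$. Let $\Omega$ be a piece of size $N'$, where $N^{1-2\kappa}\le N'\le N$.

(i) There is a set $Z_\Omega$ with $|Z_\Omega|\le\mu N^{-\eta/5}$ and $\int_{Z_\Omega^c}|f_\Omega|^q\lesssim (N')^qD(N')$.

(ii) Suppose that some parallelogram meets $\Omega$ in a copy of $[N'']^2$, with $N''\le N'$. Then for every $Z$ with $|Z|\le\mu N^{-\eta/10}$,
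$$
\|f_{N''}^\flat\|_q^q\lesssim\int_{Z^c}|f_\Omega|^q+(N')^q.
$$
\end{lem}
\begin{proof}
By \eqref{major} and the remarks above, $f_\Omega=u+v$ with $\|u\|_q^q\lesssim(N')^qD(N')$ and $\|v\|_r^r\lesssim(N')^{2r-\K}$. For $\Lambda=(N')^{2-\eta}$ we have
$$
\Lambda^{q-r}\|v\|_r^r\lesssim(N')^{q+\epsilon_0-\eta/4}\le(N')^q .
$$
The set $Z_\Omega=\{|v|>\Lambda\}$ has measure $\lesssim(N')^{-(1-\eta)\K-\eta/4}\le\mu N^{2\kappa\K-\eta/4}$. This proves (i).

For (ii), apply the multiplier of the parallelogram to $f_\Omega=f_\Omega1_{Z^c}+u1_Z+v1_Z$, and truncate at height $\Lambda$. We obtain
$$
\|f_{N''}^\flat\|_q^q\lesssim\int_{Z^c}|f_\Omega|^q+\Lambda^{q-r}\big(\|u1_Z\|_r^r+\|v\|_r^r\big).
$$
By H\"older's inequality and \eqref{apriori},
$$
\Lambda^{q-r}\|u1_Z\|_r^r\le\|u\|_q^r(\Lambda^q|Z|)^{1-r/q}\lesssim(N')^qN^{\epsilon_0-\eta/(40q)}\le(N')^q,
$$
which proves (ii).
\end{proof}

\section{An inverse theorem for decoupling}\label{sec-inverse}

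Let $G_j=\sum_{\theta\in\mc Q_j}|E_\theta g|^2$. For $\tau\in\mc Q_1$ let $G_j^\tau$ be the same sum restricted to $\theta\subset\tau$.

\begin{prop}\label{inverse}
For each $0<\gamma<1$ there are integers $m,M,C_1$ with the following property. Let $\epsilon_0\le1/m$, and let the integer $b$ be large in terms of $k$, $\gamma$ and $p$. Call $P$ a peak for $\tau\in\mc Q_1$ if
\begin{equation}\label{peak1}
\E_{\theta\in\mc Q_{mb},\,\theta\subset\tau}|F_\theta(P)|^2\le p^{\gamma mb}|F_\tau(P)|^2 .
\end{equation}
Let all sums in $P$ run over $B_{Mb}$, and put $\mc D_j=p^{j(q-2)}\sum_{\theta\in\mc Q_j}\sum_P|E_\theta g(P)|^q$. Then
\begin{align*}
\sum_P|Eg(P)|^q\le{}&p^{4q}\sum_{\tau\in\mc Q_1}\ \sum_{P\text{ peak for }\tau}|E_\tau g(P)|^q+\frac{C_1}p\mc D_1\\
&+p^{-b}\sum_{j=1}^{Mb}\Big(\mc D_j+p^{2j}\sum_PG_j(P)^{q/2}\Big).
\end{align*}
\end{prop}

The proof starts with the broad-narrow decomposition of Bourgain and Guth \cite{BG}. For the broad part we use an entropy version of the ball inflation in \cite{BDGuth,BDGuo}. Entropy inequalities have also been used to prove decoupling in \cite{Ent}.

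\subsection{Transversality and a Brascamp--Lieb inequality}

Let $V_j$ be the space of polynomials of degree at most $j$ on $\F_p^2$, modulo constants, and let $V=V_k$. For $t\in\F_p^2$ and $0\le l<k$, let $U_t^l\subset V$ be spanned by the $(z-t)^i$ with $|i|>l$. It has dimension $n-n_l$. For $t\ne t'$ put $U_{t,t'}=U_t^{k-1}+U_{t'}^{k-1}$. In affine coordinates with $t=(0,0)$ and $t'=(1,0)$, this space has the basis
\begin{equation}\label{basis}
x^iy^{k-i}\quad(0\le i\le k),\qquad \big((x-1)^i-x^i\big)y^{k-i}\quad(1\le i\le k).
\end{equation}
So it has dimension $2k+1$, meets $V_{k-1}$ in dimension $k$, and meets $V_{k-2}$ trivially.

\begin{lem}\label{BL}
There is $C_0=C_0(k)\ge1$ with the following property. Let $S\subset\F_p^2$. Let $U_z$ be one of the families $U^l_t$, $1\le l<k$, with $d=1$, or the family $U_{t,t'}$, with $d=2$. Put $\rho=\dim U_z/n$. If $Z\subset S^d$ is a set of at least $C_0p|S|^{d-1}$ parameters, then each $V$-valued random variable $Y$ satisfies
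$$
\E_{z\in Z}\HH(Y\mid Y+U_z)\le\rho\,\HH(Y).
$$
\end{lem}

For $U^l_t$ over $\R$, the linear algebra below is \cite[Theorem 2.1]{GZ}, which was conjectured in \cite{BDGuo}. The passage from subspaces to entropy is a finite version of results in \cite{BCCT,CC}. We include short proofs of both steps.

\begin{proof}
We first show that each subspace $V'$ satisfies
\begin{equation}\label{dim}
\E_{z\in Z}\dim(V'\cap U_z)\le\rho\dim V'.
\end{equation}
Extend scalars to $\overline{\F}_p$, and let $\iota(V')$ be the generic, hence minimal, value of $\dim(V'\cap U_z)$. Then $\iota(V'+V'')+\iota(V'\cap V'')\ge\iota(V')+\iota(V'')$. Call $V'$ extremal if it is zero or maximizes $\iota(V')/\dim V'$. Sums and intersections of extremal subspaces are extremal.

The sum of all minimal nonzero extremal subspaces is invariant under the affine group. Since $p>k$, it is one of the $V_j$. For $1\le j<k$ we have $\iota(V_j)/n_j<\rho$: in the first case $\iota(V_j)=\max(0,n_j-n_l)$, and in the second we use $n<2n_{k-1}$. So this sum is $V$, and the maximal ratio is $\rho$. By adding minimal extremal subspaces one at a time, we see that each extremal $V'$ has an extremal complement $V''$. For such $V'$ and for \emph{every} $z$,
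$$
\dim(V'\cap U_z)\le\dim U_z-\iota(V'')=\rho\dim V'.
$$
If $V'$ is not extremal, then $\iota(V')\le\rho\dim V'-1/n$. The generic value is attained off the zero set of a nonzero minor, of degree $O(1)$ in $z$. Fixing one point at a time, we see that this zero set has $O(p|S|^{d-1})$ points in $S^d$. This gives \eqref{dim} if $C_0$ is large.

Now let $\Psi(Y)=(1-\rho)\HH(Y)-\E_z\HH(Y+U_z)$. We need $\max\Psi\le0$. For independent $Y_1,Y_2$, the chain rule and the fact that conditioning decreases entropy give
$$
\Psi(Y_1)+\Psi(Y_2)\le\Psi(Y_1+Y_2)+\E\,\Psi(Y_1\mid Y_1+Y_2).
$$
Hence sums and differences of independent maximizers are maximizers. The convolution powers of a symmetrized maximizer converge to the uniform measure on a subspace. For that measure, $\Psi\le0$ by \eqref{dim}.
\end{proof}

\subsection{The proof of Proposition \ref{inverse}}

We take $m$ large in terms of $k$ and $\gamma$, and set $M=mk^{2m+3}$ and $W=10kM^2C_0$. The \emph{grid} consists of the multiples of $b$ in $[0,Mb]$. We identify $\mc Q_1$ with $\F_p^2$.

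\medskip\noindent{\bf The narrow part.}
Let $\lambda(P)=\max_{\tau\in\mc Q_1}|E_\tau g(P)|$, and let $S(P)$ be the set of $\tau$ with $|E_\tau g(P)|\ge p^{-2}\lambda(P)$. Both are constant on cosets of $B_1$. The squares outside $S(P)$ contribute at most $\lambda(P)$ to $|Eg(P)|$.

The system of degree two with $s=2$ has only diagonal solutions modulo $p$. Therefore
$$
\E_{Q\in B_1}\Big|\sum_{\tau\in S}c_\tau e(Q(\tau))\Big|^q\le2\|c\|_2^4\|c\|_1^{q-4}\le2|S|^{q-3}\|c\|_q^q .
$$
So the points with $|S(P)|\le Wp$ contribute at most $C_1p^{-1}\mc D_1$. The points that are peaks for some $\tau\in S(P)$ are accounted for by the first term in the proposition.

\medskip\noindent{\bf Pigeonholing.}
Normalize $g$ so that the sum over $j$ in the proposition equals $1$. Assume for contradiction that the remaining points contribute more than $p^{-b}$. We have $\lambda(P)\le1$, and the points with $\lambda(P)<p^{-nMb}$ are negligible. Also $p^{-2j-4}\lambda(P)^2\le G_j^\tau(P)\le1$ for $\tau\in S(P)$.

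Since $b$ is large, we can find a set $\mc X$ of remaining points, a set $S$ with $|S|>Wp$, and numbers $\lambda$ and $\phi_\tau(s)$, such that $|\mc X|\lambda^q\ge p^{-2b}$ and
$$
S(P)=S,\qquad\log\lambda(P)=\log\lambda+O(1),\qquad\log G_s^\tau(P)=2\log\lambda-2\phi_\tau(s)+O(1)
$$
for all $P\in\mc X$, all $\tau\in S$ and all $s>0$ in the grid. We have $\phi_\tau(s)\le s+O(1)$. The failure of \eqref{peak1} and the normalization give, respectively,
\begin{equation}\label{ends}
\phi_\tau(mb)\le(1-\tfrac\gamma2)mb+O(1),\qquad q\,\phi_\tau(s)\ge2s-O(b).
\end{equation}

Let $X$ be uniform on $\mc X$ and put $X_j=X+B_j$. Identify $B_{j+1}/B_j$ with $V$, and define
$$
h_j(U)=\HH(X_j\mid X_j+U),\qquad h_j=h_j(V),\qquad\delta(s)=s-\frac1n\sum_{j=0}^{s-1}h_j\in[0,s].
$$
Call a square $\tau\in S$, or a pair of distinct squares in $S$, \emph{good} if each of the associated subspaces $U$ satisfies
$$
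\sum_{s\le j<s'}h_j(U)\le\frac{\dim U}n\sum_{s\le j<s'}h_j
$$
for all $s<s'$ in the grid. Apply Lemma \ref{BL} conditionally on $X_{j+1}$ and sum in $j$. It follows that there are at most $kM^2C_0p$ bad squares and at most $M^2C_0p|S|$ bad pairs. So we may fix three good squares $\tau,\tau',\tau''$, not collinear in $\F_p^2$, such that the pair $(\tau,\tau')$ is good. The next three steps are written for $\tau$, and apply to all three.

\medskip\noindent{\bf $L^2$ orthogonality.}
For $j\ge1$, $G_j^\tau$ is a function on $\mc P/B_j$, and by Taylor expansion it is invariant under $U^1_\tau$. By \eqref{orth}, its average over a coset of $B_{j+1}$ is $G_{j+1}^\tau$. Thus \eqref{gibbs} gives
$$
\E\log G_j^\tau(X)+h_j-h_j(U^1_\tau)\le2+\E\log G_{j+1}^\tau(X).
$$
Sum over $1\le j<s$ and use that $\tau$ is good. For $s>0$ in the grid we get
\begin{equation}\label{L2}
\phi_\tau(s)\le\delta(s)+O(1).
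\end{equation}

\medskip\noindent{\bf Comparison with smaller squares.}
Let $s$ be in the grid, with $mb\le s\le Mb/k$. Note that $b\le s/m$. Given $X$, choose a random square $T\in\mc Q_s$ inside $\tau$, with probabilities $|E_Tg(X)|^2/G_s^\tau(X)$. Put $\Delta=2s-\HH(T\mid X)\ge0$.

Apply \eqref{gibbs} to the pair $(T,X+T^*)$. Since $\mc D_s\le1$ and $|T^*|=p^{\K s}$,
$$
\K s+q\,\E\log|E_Tg(X)|+\HH(T,X+T^*)\le-(q-2)s .
$$
In this inequality,
\begin{align*}
2\,\E\log|E_Tg(X)|&=2\log\lambda-2\phi_\tau(s)-(2s-\Delta)+O(1),\\
\HH(T,X+T^*)&=\log|\mc X|+2s-\Delta-\HH(X\mid T,X+T^*).
\end{align*}
As $(q-\K)\phi_\tau(s)\le O(s/m)$, we obtain
$$
\Delta+\K s-\HH(X\mid T,X+T^*)\le\K\phi_\tau(s)+O(s/m).
$$
For $ls\le j<(l+1)s$, the image of $T^*\cap B_{j+1}$ in $B_{j+1}/B_j$ lies in $U^l_\tau$. Hence $\HH(X_j\mid X_{j+1},T,X+T^*)\le h_j(U^l_\tau)$. Since $\tau$ is good, this range of $j$ contributes at most
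$$
\Sigma_l=(n-n_l)\big(s-\delta((l+1)s)+\delta(ls)\big)
$$
to $\HH(X\mid T,X+T^*)$. For the last range we keep more information. Put $Y=X_{(k-1)s}$. The contribution of $l=k-1$ is at most $\HH(Y\mid T,Y+T^*)$, and the same argument shows that
$$
\Gamma:=\Sigma_{k-1}-\HH(Y\mid T,Y+T^*)\ge0 .
$$
Summation by parts in $l$ now gives
\begin{equation}\label{plank}
\Delta+\Gamma+\sum_{j=1}^k(j+1)\delta(js)\le\K\phi_\tau(s)+O(s/m).
\end{equation}

\medskip\noindent{\bf The choice of scale.}
By \eqref{ends} and by \eqref{plank} at the scale $mb$, one of the points $s=jmb$, $1\le j\le k$, has $\delta(s)/s\le1-\gamma/3$. Whenever a grid point in $[s,k^2s]$ lowers this ratio by more than $1/m$, move to it. After at most $m$ moves we stop at some $s\le Mb/k^2$. Fix this $s$ and let $\sigma=\delta(s)/s$. Then $\delta(s')\ge\sigma s'-O(s/m)$ at all grid points of $[s,k^2s]$.

Comparing \eqref{L2} and \eqref{plank} at the scale $s$, we find
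\begin{equation}\label{tight}
\Delta=O(s/m),\qquad\Gamma=O(s/m),\qquad\delta(js)=\sigma js+O(s/m)\quad(1\le j\le k).
\end{equation}
Put $s_1=(k-1)s$. Using \eqref{L2} at $s_1$ and \eqref{plank} at the grid points $s'\in[s,ks]$, we also get
\begin{equation}\label{linear}
\phi_\tau(s_1)\le\sigma s_1+O(s/m),\qquad\phi_\tau(s')\ge\sigma s'-O(s/m).
\end{equation}
Finally, by \eqref{ends} and \eqref{L2},
\begin{equation}\label{sigma}
1/\K\le\sigma\le1-\gamma/3 .
\end{equation}

\medskip\noindent{\bf The contradiction.}
Let $T$ and $T'$ be the random squares in $\tau$ and $\tau'$, chosen independently given $X$. Identify $B_{ks}/B_{s_1}$ with the polynomials over $\Z/p^s$, modulo constants. The images $A,A'$ of $T^*,(T')^*$ consist of the forms of degree $k$ in $z-T$ and in $z-T'$.

The computation \eqref{basis} is valid over $\Z/p^s$. It shows that $A+A'$ is a direct summand that reduces to $U_{\tau,\tau'}$ modulo $p$. It also shows that $A\cap A'$ is generated by $\psi_{T,T'}^k$, where
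$$
\psi_{\theta,\theta'}(z)=\det(z-\theta,\theta'-\theta)\bmod p^s .
$$
Write $h(\cdot)=\HH(Y\mid T,T',Y+\cdot\,)$. The extra conditioning on $T'$ costs at most $2s-\HH(T'\mid X)=O(s/m)$, and likewise for $T$. So by \eqref{tight},
$$
h(A),\,h(A')\ge(k+1)(1-\sigma)s-O(s/m).
$$
Since the pair is good,
$$
h(A+A')\le\sum_{s_1\le j<ks}h_j(U_{\tau,\tau'})\le(2k+1)(1-\sigma)s+O(s/m).
$$
Submodularity of entropy yields
\begin{equation}\label{big}
h(A\cap A')\ge h(A)+h(A')-h(A+A')\ge(1-\sigma)s-O(s/m).
\end{equation}

We use the third square to bound the same quantity from above. For $P\in\mc X$ and for $\theta\subset\tau$, $\theta'\subset\tau'$ in $\mc Q_s$, let $\nu(P,\theta,\theta')$ count the $c\in\Z/p^s$ with
$$
P+cp^{-ks}\psi_{\theta,\theta'}^k\in\mc X+B_{s_1}.
$$
By \eqref{gibbs} and \eqref{tight},
\begin{equation}\label{small}
h(A\cap A')\le\E\log\nu(X,T,T')\le\max_{P\in\mc X}\log\E_{\theta,\theta'}\nu(P,\theta,\theta')+O(s/m),
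\end{equation}
where $\theta$ and $\theta'$ are now uniform.

The form $\psi=\psi_{\theta,\theta'}$ takes unit values on $\tau''$. Since $2s_1\ge ks$, on each square of $\mc Q_{s_1}$ inside $\tau''$ the phase $p^{-ks}\psi^k$ agrees, up to a constant, with a unit multiple of $p^{-ks}\nabla\psi\cdot z$. This unit disappears when we average in $c$.

The element $c$ has additive order $p^i$ with probability at most $p^{i-s}$. The vector $\nabla\psi$ is uniform in a nonzero residue class modulo $p$. So for such $c$, the form $cp^{-ks}\nabla\psi\cdot z$ has density at most $p^2$ with respect to the uniform measure on $\mc L_{s_1+i}$. By \eqref{orth},
$$
\E_{\theta,\theta',c}\,G_{s_1}^{\tau''}(P+cp^{-ks}\psi^k)\le p^2\sum_{i=0}^sp^{i-s}G^{\tau''}_{s_1+i}(P)\le\lambda^2p^{O(s/m)}\sum_{i=0}^sp^{i-s-2\sigma(s_1+i)} .
$$
In the last step we used $G_j^{\tau''}\le p^2G_{j+1}^{\tau''}$ to move up to the grid, and then \eqref{linear}.

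On $\mc X+B_{s_1}$ we have $G_{s_1}^{\tau''}\ge\lambda^2p^{-2\sigma s_1-O(s/m)}$, again by \eqref{linear}. Markov's inequality gives
$$
\log\E_{\theta,\theta'}\nu\le\max(0,1-2\sigma)s+O(s/m).
$$
Together with \eqref{big} and \eqref{small}, this says that $\min(\sigma,1-\sigma)=O(1/m)$. For large $m$ this contradicts \eqref{sigma}. \qed

\section{Inflating the peaks}

\emph{Lines} are the images of $\{0\}\times\Z_p$ under affine bijections $\varphi$ of $\Z_p^2$. For $K$ a power of $p$, \emph{strips of width $1/K$} are the images of $K\Z_p\times\Z_p$. Taking $\varphi$ Haar random puts probability measures on both families.

Let $\tau$ be a box or a line that is invariant under translation by $\{0\}\times\Lambda\Z_p$, where $\Lambda\ge1$ is a power of $p$. A character of frequency $\xi$ is constant on $\varphi(\tau)$ with probability at most $\Lambda/\|\xi\|$. Plancherel's theorem therefore gives
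\begin{equation}\label{radon}
\E_\varphi|\E_{\varphi(\tau)}w|^2\le\Lambda\sum_{\xi\in\T_p^2}\frac{|\widehat w(\xi)|^2}{\|\xi\|}.
\end{equation}

In the next two subsections, $0<\beta<1/2$ is a parameter. We write $A\lessapprox B$ if $A\le C'\beta^{-C}B$, where $C$ does not depend on $p$, but $C'$ may. The constants in each conclusion depend on $k$ and on those in the hypothesis. A set is \emph{dense} if its measure is $\gtrapprox1$, and \emph{few} means $\lessapprox1$. All functions are locally constant on compact open domains, and no bound depends on the scale at which they are constant.

We use three standard facts about finite sets in abelian groups, with $C\ge2$; see \cite{TV}.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers) If $A$ has at least $|A|^3/C$ additive quadruples, then some $A'\subset A$ has $|A'|\ge C^{-O(1)}|A|$ and $|A'+A'|\le C^{O(1)}|A|$.
\item (Pl\"unnecke--Ruzsa) If $|A+A|\le C|A|$, then $|lA-l'A|\le C^{l+l'}|A|$.
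\item (Ruzsa covering) If $|A+B|\le C|B|$, then $C$ translates of $B-B$ cover $A$.
\end{itemize}

\subsection{Approximate polynomials}

The first lemma says that $\Z_p$ has no approximate derivations. Its proof follows the sum-product philosophy of \cite{BKT}.

\begin{lem}\label{derivation}
Let $W\subset\Z_p$, let $\mc G\subset W^2$ be dense, and let $A:W\to\T_p$. Assume that $A(h_1)+A(h_2)$ depends only on $h_1+h_2$ on $W^2$. Assume also that $h_1A(h_2)+h_2A(h_1)$ depends only on $h_1h_2$ on $\mc G$. Then $A(h)-ch$ is constant on a dense set, for some $c\in\T_p$.
\end{lem}
\begin{proof}
Work in the ring $\Z_p\oplus\T_p\varepsilon$, where $\varepsilon^2=0$, with Haar measure times counting measure. Let $\Gamma=\{h+A(h)\varepsilon:h\in W\}$ and $\mc H=\Gamma-\Gamma$. Both $\Gamma+\Gamma$ and $\mc H$ are graphs, so they have measure at most $1$. Passing to a finite quotient, we see that $|3\Gamma-2\Gamma|\lessapprox1$, and that few translates of $\mc H$ cover $\mc H+\mc H$.

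Call $x$ \emph{tame} if few translates of $\mc H$ cover $x\mc H$. Sums, differences and products of boundedly many tame elements are tame. Moreover,
\begin{equation}\label{tame}
\vartheta\varepsilon\text{ is tame}\quad\Longrightarrow\quad\|\vartheta\|\lessapprox1 .
\end{equation}
Indeed, $\vartheta\varepsilon\mc H$ consists of at least $|W|\|\vartheta\|$ points of $\T_p\varepsilon$, and a translate of a graph contains at most one of them.

The units $\xi$ act on $\Z_p^2$ by $(h_1,h_2)\mapsto(\xi h_1,h_2/\xi)$, preserving measure. By Cauchy--Schwarz, $\mc G\cap\xi^{-1}\mc G$ is dense for all $\xi$ in a dense set $\Xi$. For each $\xi\in\Xi$ fix $h_2$, with $|h_2|_p\gtrapprox1$, for which the fiber $W_\xi$ of this intersection is dense. For $h\in W_\xi$ the hypothesis reads
$$
h_2\big(A(\xi h)-\xi A(h)\big)=h\big(\xi A(h_2)-\xi^2A(h_2/\xi)\big).
$$
Write the last bracket as $h_2\vartheta_\xi$. Then
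\begin{equation}\label{leib}
\|A(\xi h)-\xi A(h)-h\vartheta_\xi\|\lessapprox1\qquad(h\in W_\xi).
\end{equation}
Let $\Gamma_\xi$ be the part of $\Gamma$ above $W_\xi$. By \eqref{leib}, few translates of $\Gamma$ cover $(\xi+\vartheta_\xi\varepsilon)\Gamma_\xi$. By Ruzsa covering, few translates of $\Gamma_\xi-\Gamma_\xi$ cover $\mc H$. So $\xi+\vartheta_\xi\varepsilon$ is tame.

Cauchy--Schwarz and Plancherel give $|\E_{\xi,\xi'\in\Xi}\,e(\zeta\xi\xi')|\le|\Xi|^{-1}\|\zeta\|^{-1/2}$. Hence the law of $\xi_1\xi_2+\xi_3\xi_4-\xi_5\xi_6-\xi_7\xi_8$, with the $\xi_i$ independent and uniform in $\Xi$, has Fourier coefficients in $[0,|\Xi|^{-4}\|\zeta\|^{-2}]$. Its continuous density is at least $1-|\Xi|^{-4}p^{-l}$ on $p^l\Z_p$. This is positive for some $l$ with $p^l\lessapprox1$.

Each $x\in p^l\Z_p$ therefore has a tame lift $x+\vartheta(x)\varepsilon$, and all the $\vartheta(x)$ lie in one finite subgroup of $\T_p$. By \eqref{tame}, there is a subgroup $Z$ with few elements that contains
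$$
\vartheta(x+x')-\vartheta(x)-\vartheta(x')\quad\text{and}\quad\vartheta(p^l\xi)-\xi\vartheta(p^l)-p^l\vartheta_\xi
$$
for all $x,x'\in p^l\Z_p$ and $\xi\in\Xi$. Modulo $Z$, the map $\vartheta$ is a homomorphism into a finite $p$-group. Since $\Z_p=\Z+p^j\Z_p$ for every $j$, it is $\Z_p$-linear. Thus $p^l\vartheta_\xi\in Z$.

Now \eqref{leib} shows that $\|A(\xi h)-\xi A(h)\|\lessapprox1$ for a dense set of pairs $(\xi,h)$. Fix a popular $h$ with $|h|_p\gtrapprox1$, write $A(h)=ch$, and pigeonhole the value of $A(\xi h)-c\xi h$.
\end{proof}

A \emph{relation of order $j$ and length $l$} in $Y\subset\Z_p$ is a measure $\mu=\sum_{i=1}^l\pm\delta_{y_i}$, with $y_i\in Y$, that annihilates the polynomials of degree at most $j$. We say that $u:Y\to\T_p$ has \emph{type $j$} if, for each $l$, $\mu(u)$ takes $\lessapprox_l1$ values on these relations.

Our basic examples are the iterated differences $\Delta_{h_1}\cdots\Delta_{h_j}$ at a point $y$. Such a difference is a relation of order $j-1$, and its $j$-th moment is $j!\,h_1\cdots h_j$. If $Y$ is dense, Cauchy--Schwarz shows that the cube $\{y+\omega\cdot h:\omega\in\{0,1\}^j\}$ lies in $Y$ for a dense set of $(y,h)$. The corresponding products $h_1\cdots h_j$ then also fill a dense set.

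\begin{lem}\label{types}
Let $u$ have type $j$ on a dense set $Y$.

(a) For each fixed $l$ there is a dense subset on which $\mu(u)=0$ for all relations of order $j$ and length at most $l$.

(b) Let $j\ge1$. Suppose that for each $x$ in a dense set $Z$ there is a relation $\mu_x$ of order $j-1$ and bounded length, with $j$-th moment $x$. If $\mu_x(u)$ does not depend on $x$, then $u$ has type $j-1$.
\end{lem}
\begin{proof}
(a) We use a random restriction in the spirit of \cite{Gow}. If $z\in\T_p$ is nonzero and $x\in\Z_p$ is random, then $xz$ is at distance at least $1/4$ from $0$ in $\R/\Z$ with probability at least $1/3$. Suppose $\mu(u)$ takes $T$ values. Then there are $O(1+\ln T)$ elements $x_i$ such that each nonzero value is detected in this way by one of them. Pigeonhole so that each $x_iu(y)$ lies in a fixed arc of length $1/(5l)$. This costs a factor $(2T)^{O_l(1)}$ and excludes all nonzero values.

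(b) Let $\mu^1,\dots,\mu^T$ be relations of order $j-1$ and length $l$, with distinct values on $u$ and with $j$-th moments $x_1,\dots,x_T$. Some point $z$ lies in at least $T|Z|$ of the sets $x_i+Z$. The differences of the corresponding measures $\mu^i+\mu_{z-x_i}$ are relations of order $j$, and they take at least $T|Z|$ values on $u$. So $T\lessapprox_l1$.
\end{proof}

\begin{lem}\label{poly}
Let $0\le j\le k$. If $u$ has type $j$ and $yu$ has type $j+1$ on a dense set, then $u$ agrees with a polynomial of degree at most $j$ on a dense subset.
\end{lem}
\begin{proof}
If $j=0$, then $u$ takes few values. Let $j\ge1$. By Lemma \ref{types}(a), we may assume that the relations of order $j$ annihilate $u$ and those of order $j+1$ annihilate $yu$, up to length $2^{j+2}$.

On cubes in the set, $\Delta_{h_1}\cdots\Delta_{h_j}u(y)$ is then a function $\Lambda(h_1\cdots h_j)$ of the product alone, and $\Lambda$ respects additive quadruples. The differences of $u$ of order $j+1$ vanish. Hence
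\begin{equation}\label{cube}
\Delta_{h_1}\cdots\Delta_{h_{j+1}}(yu)=\sum_{i=1}^{j+1}h_i\,\Lambda\Big(\prod_{i'\ne i}h_{i'}\Big),
\end{equation}
and the left side depends only on $h_1\cdots h_{j+1}$.

Fix $y$ and $h_3,\dots,h_{j+1}$ so that the set $\mc G$ of admissible $(h_1,h_2)$ is dense, and so that $v=h_3\cdots h_{j+1}$ has $|v|_p\gtrapprox1$. The terms with $i\ge3$ in \eqref{cube} depend only on $h_1h_2$. So Lemma \ref{derivation} applies to $A(h)=\Lambda(vh)$ on the projection of $\mc G$. Write the resulting slope as $j!\,vc$, and put $u_1=u-cy^j$. Lemma \ref{types}(b) shows that $u_1$ has type $j-1$.

By (a), the differences of $u_1$ of order $j$ vanish on a dense subset. There the differences of $yu_1$ of order $j+1$ vanish too, by \eqref{cube}. By (b), $yu_1$ has type $j$. Induction on $j$ finishes the proof.
\end{proof}

\subsection{Testing along lines}

\begin{lem}\label{coeff}
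Let $Y\subset\Z_p$, $|\chi|\le1$ and $u_1,\dots,u_k:Y\to\T_p$. Suppose that for a dense set of $(x,t)\in\Z_p^2$ there is a polynomial $P=P_{x,t}$ of degree at most $k$ with
\begin{equation}\label{corr}
\Big|\int_Y\chi(y)\,e\Big(\sum_{j=1}^ku_j(y)(x+ty)^j-P(y)\Big)dy\Big|\gtrapprox1 .
\end{equation}
Then on some dense subset of $Y$ each $u_j$ is a polynomial of degree at most $k-j$.
\end{lem}
\begin{proof}
Take a power $L$ of $p$ such that all the data are periodic modulo $L$, and such that $L$ annihilates the $u_j$ and the polynomials $P$. Put
$$
\Phi(y)=(y,\dots,y^k)\bmod L,\qquad\Psi(y)=\big(y^lu_j(y)\big)_{1\le j\le k,\ 0\le l\le j}.
$$
Let $\mu$ be the image under $(\Phi,\Psi)$ of Haar measure restricted to $Y$. Let $\nu=\mu^{*s}$ with $s=k^2+1$. By \eqref{hua}, a sum of $s$ or more terms $\pm\Phi(y_i)$ takes each value with probability $O(L^{-k})$. In particular the $\Phi$-marginal of $\nu$, and $\nu$ itself, are $O(L^{-k})$.

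Raise \eqref{corr} to the power $4s$, sum over all $P$ annihilated by $L$, and average in $(x,t)$. With $2s$ signs of each kind, we get
$$
1\lessapprox L^k\int_{Y^{4s}}1_{\sum\pm\Phi(y_i)=0}\,\Big|\E_{x,t}\,e\Big(\sum_{j,l}\binom jlx^{j-l}t^l\sum_i\pm y_i^lu_j(y_i)\Big)\Big| .
$$
By \eqref{hua} we may restrict to $\|\sum\pm\Psi(y_i)\|\lessapprox1$, and then to a single value of this sum. Cauchy--Schwarz gives $\|\nu*\nu\|_2^2\gtrapprox L^{-k}$.

For a suitable $c\gtrapprox1$, the set $\{\nu\ge cL^{-k}\}$ therefore has $\lessapprox L^k$ elements and $\gtrapprox L^{3k}$ additive quadruples. It contains a set $A$ with $\nu(A)\gtrapprox1$ and $|A+A|\lessapprox L^k$. The projection $\pi(A)$ of $A$ to the $\Phi$-coordinates has $\gtrapprox L^k$ elements. Some translate of $A$ has $\mu$-measure $\gtrapprox1$, and we let $Y'$ be its preimage.

If the relations of order $k$ and length $2l$ in $Y'$ take $T$ values on $\Psi$, then
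$$
T\,|\pi(A)|\le|(l+1)A-lA|\lessapprox_lL^k .
$$
So all components of $\Psi$ have type $k$ on $Y'$, and hence also type $k+1$. By Lemma \ref{poly}, all the $u_j$ are polynomials of degree at most $k$ on a dense subset.

Suppose that $u_j$ has leading term $cy^d$ with $d+j>k$. The differences of $y^ju_j$ of order $d+j$ equal $(d+j)!\,c\,h_1\cdots h_{d+j}$, and they take few values. As $p>2k$, this forces $\|c\|\lessapprox1$. Thus $cy^d$ is constant on a dense subset, and we can lower the degree.
\end{proof}

\begin{prop}\label{test}
Let $w:\Z_p^2\to\C$ satisfy $|w|\le1$. Suppose that on each line of a dense family, $w$ has correlation $\gtrapprox1$ with some polynomial phase of degree at most $k$. Then $|\int w\,e(Q)|\gtrapprox1$ for some $Q\in\mc P$.
\end{prop}
\begin{proof}
We may assume that the lines have the form $\{(x+ty,y)\}$. Choose their phases $P_{x,t}(y)$ locally constant in $(x,t)$. Define $w_t(x+ty,y)=c_{x,t}e(P_{x,t}(y))$. Here $c_{x,t}$ is zero off the family, and on the family it is the unimodular constant that makes the correlation positive.

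We have $\int w\,\E_tw_t\gtrapprox1$, so $\E_t|\langle w_t,w_{t_0}\rangle|\gtrapprox1$ for some $t_0$. After a shear we may take $t_0=0$. Then $w_0$ correlates with $e(P_{x,t})$ on a dense subfamily. We pigeonhole so that $|t|_p=p^{-j}\gtrapprox1$ and $x\bmod p^j$ are fixed.

These lines lie in one strip of width $p^{-j}$, whose indicator is an average of characters. It therefore suffices to find a correlation on this strip, which we rescale to $\Z_p^2$. The slopes are now units, so we can exchange the two coordinates. We arrive at a dense family of lines $\{(x+ty,y)\}$ on which
$$
\Big|\int w(x+ty,y)\,e(P_{x,t}(y))\,dy\Big|\gtrapprox1,
$$
and on which \eqref{corr} holds with the same polynomials, with $Y=\Z_p$, and with a lower bound $c\gtrapprox1$. The functions $\chi$ and $u_j$ come from $w_0$.

As long as the integral \eqref{corr} over $Y$ is at least $c/2$ on half of the family, remove from $Y$ the subset given by Lemma \ref{coeff}. This stops after few steps. Hence \eqref{corr} holds for one of the removed sets $Y'$, on a dense subfamily.

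For $y\in Y'$ we have $\sum u_j(y)x^j=Q(x,y)$ with $Q\in\mc P$. Apply Lemma \ref{few} to $\chi1_{Y'}$. On a dense subfamily, $Q(x+ty,y)-P_{x,t}(y)$ equals a fixed polynomial $R(y)$ up to a constant. So $w\,e(Q-R)$ has mean of size $\gtrapprox1$ on a dense family of lines. By \eqref{radon} and Plancherel, its few lowest frequencies carry $L^2$ mass $\gtrapprox1$. One of its Fourier coefficients is therefore $\gtrapprox1$.
\end{proof}

\begin{cor}\label{glue}
Let $|w|\le1$. Suppose that for each strip $\ell$ in a dense family of strips of width $1/K$ there is $P_\ell\in\mc P$ with $|\E_{z\in\ell}\,w\,e(P_\ell)|\gtrapprox1$. Then there is $Q\in\mc P$ with $\|P_\ell-Q\|_\ell\lessapprox1$ on a dense subfamily. The bounds do not depend on $K$.
\end{cor}
\begin{proof}
Let $\psi=\E_\ell\,Kc_\ell1_\ell\,e(P_\ell)$, with the $c_\ell$ chosen as in the last proof. Parallel strips are disjoint, so $|\psi|\le1$. From $\int w\psi\gtrapprox1$ we get $\int|\psi|^2\gtrapprox1$. Thus $\psi$ correlates with $e(P_\ell)$ on a dense family of strips, and hence on a dense family of lines inside them.

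By Proposition \ref{test}, $|\int\psi\,e(-Q)|\gtrapprox1$ for some $Q$. Then $e(P_\ell-Q)$ has mean of size $\gtrapprox1$ on the strips of a dense subfamily, and \eqref{hua} applies.
\end{proof}

\subsection{From thin strips to wide strips}

Let $K=p^a$ with $a$ even, and let $L=K^{1/2}$. Each strip $\ell$ of width $1/K$ lies in a unique strip $\ell^+$ of width $1/L$. For a box $\tau$ with $\tau^*\subset B_{2ka}$ put
$$
I_\tau=\sum_{P\in B_{2ka}/\tau^*}|F_\tau(P)|^q .
$$
Let $I_\ell^{peak}$ be the part of $I_\ell$ that comes from the \emph{peaks} of $\ell$. By this we mean the classes $P$ with
\begin{equation}\label{peak2}
\E_{z\in\ell}|g(z)|^2\le K^\gamma|F_\ell(P)|^2,\qquad F_\ell(P)\neq0 .
\end{equation}

\begin{prop}\label{inflate}
There is $\gamma\in(0,1)$, depending only on $k$, such that for $K$ large in terms of $k$ and $p$,
$$
\E_\ell\max\big(I_\ell^{peak}-2^qI_{\ell^+},0\big)\le K^{-\gamma}\,\E_{\theta\in\mc Q_{2a}}I_\theta .
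$$
\end{prop}
\begin{proof}
For $z\in\theta\in\mc Q_{2a}$ put $\mc M(z)=\max_{P\in B_{2ka}}|F_\theta(P)|$. Normalize so that $\|\mc M\|_q=1$. Then $\E_\theta I_\theta\ge1$. Let $\mc M_\ell$ be the mean of $\mc M$ on $\ell$. By Lemma \ref{few}, each strip has at most $K^{C\gamma}$ peaks, with $C=C(k)$. Their heights $|F_\ell(P)|$ are at most $\mc M_\ell$. Set $\beta=K^{-4(C+2)\gamma}$.

\smallskip\noindent{\it Discarding rare events.}
If $w_j$ is the conditional expectation of $w$ on $\mc Q_j$, then $\|w_j\|_2\le p^{j/3}\|w\|_{3/2}$. So \eqref{radon} gives
$$
\E_\ell|\E_{z\in\ell}w|^2\le\sum_{j\ge0}p^{-j}\|w_j\|_2^2\lesssim\|w\|_{3/2}^2 .
$$
With $w=\mc M^{2q/3}$ and Jensen's inequality, this yields $\E_\ell\mc M_\ell^{4q/3}\lesssim1$. By H\"older, an event of probability $O(\beta)$ contributes $O(K^{C\gamma}\beta^{1/4})=O(K^{-2\gamma})$ to $\E_\ell I_\ell^{peak}$. We may discard boundedly many such events. In particular we discard the strips with $\mc M_\ell>1/\beta$. We also discard the peaks of height less than $\beta$, which contribute at most $K^{C\gamma}\beta^q$.

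\smallskip\noindent{\it A short list of phases.}
A strip with a surviving peak has $\E_{z\in\ell}|g|^2\le\beta^{-3}$. Put $w=\frac12\beta^4g1_{|g|\le2\beta^{-4}}$. Then $|w|\le1$, and $|\E_{z\in\ell}\,w\,e(P)|\ge\beta^5/4$ for each surviving peak.

Corollary \ref{glue} provides a power $\Lambda\lessapprox1$ of $p$ with the following property. If we select one surviving peak $P_\ell$ on each strip of a family of measure at least $\beta$, then some $Q$ satisfies $\|P_\ell-Q\|_\ell\le\Lambda$ on a subfamily of measure at least $1/\Lambda$.

Apply this repeatedly to the peaks not yet covered. We get polynomials $Q_1,\dots,Q_T$, with $T\le K^{C\gamma}\Lambda$, such that outside a family of strips of measure $\beta$, each surviving peak has $\|P-Q_i\|_\ell\le\Lambda$ for some $i$. If $\gamma$ is small in terms of $k$, then
\begin{equation}\label{room}
2T(\Lambda/L)^{1/2}\le\beta^2/2 .
\end{equation}
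In particular $\Lambda\le K$. Since $\ell^*\subset B_{ka}$, all the $Q_i$ lie in $B_{2ka}$.

\smallskip\noindent{\it Widening.}
For a random affine bijection $\varphi$, put $\varphi_K(x,y)=\varphi(Kx,y)$ and $\varphi_L(x,y)=\varphi(Lx,y)$. These maps parametrize $\ell$ and $\ell^+$. Let $g_i=g\,e(Q_i)$ and
$$
\mc E_i(\varphi)=\E_\omega\big|\E_{\varphi_K(\omega)}g_i-\E_{\varphi_L(\omega)}g_i\big|,
$$
where $\omega$ runs over the squares of side $1/\Lambda$.

Both boxes are unions of squares from $\mc Q_{2a}$. So we may replace $g_i$ by its conditional expectation on $\mc Q_{2a}$, whose $L^2$ norm is at most $\|\mc M\|_2\le1$. The frequencies with $\|\xi\|\le L$ do not contribute, because $\varphi_K\equiv\varphi_L\bmod L$. For the other frequencies we use \eqref{radon}, and find that $\E_\varphi\mc E_i\le2(\Lambda/L)^{1/2}$. By \eqref{room}, outside an event of probability $\beta$ we have $\mc E_i\le\beta/2$ for all $i$.

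Fix a $\varphi$ that has not been discarded. Given a surviving peak $P$ of $\ell$, take the least $i$ with $\|P-Q_i\|_\ell\le\Lambda$. Define $P^+\in B_{2ka}/(\ell^+)^*$ by
$$
(P^+-Q_i)\circ\varphi_L=(P-Q_i)\circ\varphi_K .
$$
This common phase is constant on each $\omega$. Therefore
$$
|F_{\ell^+}(P^+)|\ge|F_\ell(P)|-\mc E_i\ge\tfrac12|F_\ell(P)| .
$$
It remains to check that $P\mapsto P^+$ is injective. If $P_1^+=P_2^+$, then
$$
\|Q_{i_1}-Q_{i_2}\|_\ell\le\|Q_{i_1}-Q_{i_2}\|_{\ell^+}\le\Lambda .
$$
The ultrametric inequality and the minimality of the indices give $i_1=i_2$. Hence $P_1=P_2$ modulo $\ell^*$.
\end{proof}

\section{The final iteration}\label{sec-final}

We now prove \eqref{minor}. Take $\gamma$ from Proposition \ref{inflate}. Apply Proposition \ref{inverse} with $\gamma/(3k)$ in place of $\gamma$ to obtain $m$, $M$ and $C_1$. Set
$$
\epsilon_0=\min(\kappa/2,\ \gamma/4,\ 1/m).
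$$
These constants depend only on $k$. Next fix a large prime $p$. Then take $K=p^a$, with $a$ a large multiple of $2m$, and put $b=3ka/m$.

The set $\Z^2\cap\tau$ of integer points in a box is a coset of a lattice of index $1/|\tau|$. Call $\tau$ \emph{round} if this lattice has no nonzero vector of sup norm at most $|\tau|^{-1/2}/10$. The lattice then has a basis of vectors of length $\sim|\tau|^{-1/2}$. So there is an absolute constant $C_2$ with two properties for round $\tau$. First, $[N]^2\cap\tau$ is a piece of size $\max(1,C_2N|\tau|^{1/2})$. Second, a suitable parallelogram cuts out of it a copy of $[N'']^2$, for any $N''\le N|\tau|^{1/2}/C_2$.

\begin{prop}\label{growth}
Let $\Theta=2C_2^2K^{1/4}$. If $D(N_0)$ is large enough in terms of $K$, then
$$
D(\Theta N_0)\gtrsim_pK^{\epsilon_0/4}D(N_0).
$$
\end{prop}

For large $K$, the proposition gives $D(\Theta N_0)\ge\Theta^{(1-\eta/2)\epsilon_0}D(N_0)$. If $D$ were unbounded, we could iterate this inequality, and we would contradict \eqref{apriori}. So the proposition implies \eqref{minor}.

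\begin{proof}
Since $D$ is nondecreasing, we may assume that the maximum defining $D_0=D(N_0)$ is attained at $N_0$. In particular $N_0$ is large in terms of $K$. Put $N=\lceil C_2K^{1/2}N_0\rceil$, and write $f_\tau=f_{[N]^2\cap\tau}$.

\medskip\noindent{\bf Removing the major arcs.}
Define $j_1$ by $p^{j_1}\le N^\kappa<p^{j_1+1}$. There are $O(K^2N^{4\kappa})$ round boxes with $K^{-1}p^{-2j_1}\le|\tau|\le K^{-1/2}$. Take the union of their exceptional sets from Lemma \ref{rescale}(i), and add the group $B_{k(j_1+a)}$ to it. The resulting set $Z$ is invariant under this group, and $|Z|\le\mu N^{-\eta/10}$. For all these boxes,
\begin{equation}\label{upper}
\int_{Z^c}|f_\tau|^q\lesssim(N|\tau|^{1/2})^q\,D(C_2N|\tau|^{1/2}).
\end{equation}
For each round strip $\ell$ of width $1/K$, Lemma \ref{rescale}(ii) gives
\begin{equation}\label{low}
\int_{Z^c}|f_\ell|^q\gtrsim N_0^qD_0 .
\end{equation}

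\medskip\noindent{\bf The square functions are small.}
Fix a round strip $\ell$, and an affine bijection $\varphi$ from $\Z^2$ onto $\Z^2\cap\ell$. In this step and the next we use $\alpha\circ\varphi$ as the variable, and we write $f_\theta$ for $f_{\varphi(\theta)}$. The set $Z$ descends to a set that is invariant under $B_{kj_1}$. The boxes $\varphi(\theta)$ are round. If $p\ge2C_2^2$, then \eqref{upper} gives
\begin{equation}\label{children}
\int_{Z^c}|f_\theta|^q\lesssim(N_0p^{-j})^qD_0\qquad(\theta\in\mc Q_j,\ 1\le j\le j_1).
\end{equation}
Let $G_j=\sum_{\theta\in\mc Q_j}|f_\theta|^2$. We claim that for $j\ge1$,
\begin{equation}\label{highlow}
\int_{Z^c}G_j^{q/2}\lesssim N_0^q(1+p^{-2j}D_0).
\end{equation}
This is a high-low estimate in the sense of \cite{GMW,GLY}. The projections and the interpolation below are the analogues of those used for the parabola in \cite[Section 2]{DFGGL}.

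Let $\mc A_H$ denote averaging over translations by $H$, and put $\Pi_\theta=\mc A_{\theta^*}(1-\mc A_{\mc L_{j+1}})$ for $\theta\in\mc Q_j$. By \eqref{orth},
$$
G_j-G_{j+1}=\sum_{\theta\in\mc Q_j}\Pi_\theta|f_\theta|^2 .
$$
Let $t$ and $t'$ lie in distinct squares $\theta$ and $\theta'$. Then $\theta^*+(\theta')^*$ contains $p^{-2j}(R(z-t)-R(z-t'))$ for every integral quadratic form $R$. As $|t-t'|_p\ge p^{1-j}$, it contains $\mc L_{j+1}$. So the projections $\Pi_\theta$ are mutually orthogonal. They are also bounded on $L^\infty$, and for $j\le j_1$ they commute with multiplication by $1_{Z^c}$.

Interpolate between the resulting $l^2L^2\to L^2$ and $l^1L^\infty\to L^\infty$ bounds. For $j\le j_1$ we get
$$
\|(G_j-G_{j+1})1_{Z^c}\|_{q/2}\lesssim p^{2j(1-2/q)}\max_\theta\|f_\theta1_{Z^c}\|_q^2\lesssim N_0^2(p^{-2j}D_0)^{2/q}.
$$
For $j>j_1$ with $p^j\le2C_2^2N_0$, we omit $1_{Z^c}$ and use the second bound in \eqref{apriori}. This replaces $D_0$ by $N^{2\epsilon_0}$, and these terms add up to $O(N_0^2)$. For larger $j$, each $f_\theta$ has at most one term, so $G_j\lesssim N_0^2$. Summing in $j$ proves \eqref{highlow}.

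\medskip\noindent{\bf Finding peaks.}
Using \eqref{link}, apply Proposition \ref{inverse} on each coset of $B_{Mb}$ in $Z^c$, and integrate. We may assume $D_0\ge p^{2Mb}$ and $j_1\ge Mb$. By \eqref{children} and \eqref{highlow}, the two error terms are
$$
\lesssim\big(C_1p^{-1}+Mb\,p^{-b}\big)N_0^qD_0 .
$$
The implicit constants here and in \eqref{low} depend only on $k$. So the errors are absorbed if $p$, and then $K$, are large. Returning to the original variable, we have proved that
\begin{equation}\label{found}
N_0^qD_0\lesssim_p\E_{\ell'}\int_{Z^c\cap\,\mathrm{Peak}(\ell')}|f_{\ell'}|^q .
\end{equation}
Here $\ell'=\varphi(\tau)$ with $\tau\in\mc Q_1$, and $\mathrm{Peak}(\ell')$ is the set where \eqref{peak1} holds, with the factor $p^{\gamma mb/(3k)}=K^\gamma$.

Since $mb=3ka$, the boxes appearing in \eqref{peak1} refine the partition of $\ell'$ by $\mc Q_{2ka+1}$. By Cauchy--Schwarz, on $\mathrm{Peak}(\ell')$ we have
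\begin{equation}\label{peak3}
\E_{\theta\in\mc Q_{2ka+1},\,\theta\subset\ell'}\frac{|f_\theta|^2}{|\theta|^2}\le K^\gamma\frac{|f_{\ell'}|^2}{|\ell'|^2}.
\end{equation}

\medskip\noindent{\bf Inflating them.}
A nonzero integer vector that is exactly divisible by $p^j$ lies in the lattice of a random strip with probability at most $p^j/K$. At most $8K/(100p^{2j})$ such vectors have sup norm at most $K^{1/2}/10$. So $\ell$ is round with probability at least $9/10$, and the same is true of $\ell^+$.

The boxes $\ell'$ are exactly the strips of relative width $1/K$ in the squares $\omega\in\mc Q_1$. They are uniformly distributed when $\ell$ and $\tau$ are. Rescale each $\omega$ to $\Z_p^2$. Apply Proposition \ref{inflate} on each coset of $B_{2ka}$ in $Z^c$, with $g$ given by \eqref{link} for $J=2ka$. The inequality in \eqref{peak2} is then \eqref{peak3}. Keep only the strips for which both $\ell$ and $\ell^+$ are round, and integrate.

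Up to a common factor, $I_\tau$ integrates to $|\tau|^{\K/2-q}\int_{Z^c}|f_\tau|^q$. By \eqref{upper}, this is
$$
\lesssim N^q|\tau|^{-\epsilon_0/2}D(C_2N|\tau|^{1/2}).
$$
The thin strips, the wide strips and the small squares have measures $p^{-2}K^{-1}$, $p^{-2}K^{-1/2}$ and $p^{-2}K^{-4}$. Using \eqref{found} for the thin strips, we obtain
$$
K^{\epsilon_0/2}D_0\lesssim_pK^{\epsilon_0/4}D(\Theta N_0)+K^{2\epsilon_0-\gamma}D_0 .
$$
The last term is absorbed for large $K$, and the proposition follows.
\end{proof}

\section{Appendix: The major arcs}

Here we prove \eqref{major}. For $\alpha\in(\Q/\Z)^n$ let $S(\alpha)$ be the mean of the periodic function $e(\alpha(z))$ on $\Z^2$. For $\beta\in\R^n$ let $I(\beta)=\int_{[0,1]^2}e(\beta(z))\,dz$. We quote two results.

By \cite[Theorem 1.3]{PPW}, the following holds if $\eta$ is small in terms of $k$ and $N$ is large. If $|f_N(\alpha)|>N^{2-\eta}$, then $\alpha=\alpha'+\beta$, where $\alpha'$ is rational with common denominator at most $N^{2k\eta}$, and $|\beta_i|\le N^{2k\eta-|i|}$.

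By the solution of the two dimensional Tarry problem in \cite{BGZZ}, $I\in L^t(\R^n)$ for all $t>\K/2+2$. In particular $I\in L^r$.

For $\alpha$ as above, splitting the sum into residue classes gives
$$
f_N(\alpha)=N^2S(\alpha')\,I\big((N^{|i|}\beta_i)_i\big)+O(N^{1+4k\eta}).
$$
For small $\eta$ the error is at most $|f_N(\alpha)|/2$. So the left side of \eqref{major} is $\lesssim N^{2r-\K}\sum_{\alpha'}|S(\alpha')|^r$. This sum is an Euler product, and it converges by the next lemma.

\begin{lem}
For every prime $p$ we have $\sum_{P\in\mc P,\,P\ne0}|S(P)|^r\lesssim p^{-5/4}$.
\end{lem}
\begin{proof}
Note that $r\ge2n$. If $\|P\|=p$, Weil's bound along lines gives $|S(P)|\lesssim p^{-1/2}$. Also $\sum_{P\in B_1}|S(P)|^4\lesssim p^{n-4}$. Both bounds are trivial for $p\le k$. So these $P$ contribute $O(p^{n-2-r/2})=O(p^{-2})$.

Now let $\|P\|\ge p^2$. Partition $\Z_p^2$ into the maximal squares $\theta$ with $\|P\|_\theta\le p$. Call such a square \emph{active} if $\int_\theta e(P)\ne0$. Fix $j\ge1$ and put $h=p^j$.

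\smallskip\noindent{\it There are $O(h)$ active squares in $\mc Q_j$.}
Lift the coefficients of $P$ to $\Q_p$, and let $t$ lie in an active square. Let $A\ge p^2$ be the largest absolute value of a nonconstant coefficient of $P(t+p^{j-1}z)$. If $A$ were attained by a linear coefficient, then $P$ would be a nontrivial linear phase on the square, and the integral would vanish. So $A$ is attained in some degree $l+1\ge2$, and not in degree one.

If $p>k$, there is therefore a direction $v\in\{(1,0),\dots,(1,k)\}$ with
$$
|\partial_v^{l+1}P(t)|_p>p^{(j-1)l}|\partial_vP(t)|_p .
$$
Let $u$ be the restriction of $\partial_vP$ to the line through $t$ in the direction $v$. The quotient $u^{(l)}/(l!\,u)$ is an elementary symmetric function of the numbers $1/(t-\zeta)$, where $\zeta$ runs over the roots of $u$ in $\overline{\Q}_p$. Hence $|t-\zeta|_p<p^{1-j}$ for some root. On each line, such points form a set of measure at most $kp^{-j}$. Summing over $v$, we see that the active squares have total measure $O(1/h)$. For $p\le k$ the same argument applies, with a loss of constants that depend on $k$.

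\smallskip\noindent{\it Two squares.}
Let $\theta,\theta'\in\mc Q_j$ be at distance $L/h$, with $L=1$ if they coincide. We claim that
$$
|\theta^*\cap(\theta')^*|\lesssim h^\K L^{-5}.
$$
Choose affine coordinates with $\theta=\Z_p^2$ and $\theta'=(\lambda,0)+\Z_p^2$, where $|\lambda|_p=L$. The elements of $\theta^*$ then have coefficients in $\Z_p$. Membership in $(\theta')^*$ requires $\partial_xP$, $\partial_yP$ and $\frac12\partial_y^2P$ to be integral at $(\lambda,0)$. Given the other coefficients, this determines those of $x^k$, $x^{k-1}y$ and $x^{k-2}y^2$ to within $O(L^{1-k})$, $L^{1-k}$ and $L^{2-k}$. The claim follows, since $3k-4\ge5$.

\smallskip\noindent{\it Summation.}
For $i\in\{0,1\}$, let $\nu(P)$ count the active $\theta\in\mc Q_j$ with $\|P\|_\theta=p^i$. They contribute $O(p^{-i/2}h^{-2}\nu(P))$ to $S(P)$. At least half of the ordered pairs of these squares have $L^2\ge\nu/2$. Therefore
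$$
\nu^r\lesssim\sum_{\theta,\theta'}\min(L^2,h)^{r-2},
$$
the sum running over these pairs. A given pair occurs for $O(p^{in}h^\K L^{-5})$ polynomials $P$, and at most $h^2L^2$ pairs have a given $L$. Thus
$$
\sum_P\big(p^{-i/2}h^{-2}\nu(P)\big)^r\lesssim h^{\K+2-2r}\sum_LL^{-3}\min(L^2,h)^{r-2}\lesssim h^{\K-r-\frac32}=h^{-5/4}.
$$
Minkowski's inequality in $i$ and $j$ finishes the proof.
\end{proof}

Finally, let $k=2$ and let $p$ be odd. The $p^2(p-1)$ polynomials
$$
\frac{c_1(x+c_3y)^2+c_2(x+c_3y)}p,\qquad c_1\not\equiv0\bmod p,
$$
all have $|S|^8=p^{-4}$. So $\sum_{\alpha'}|S(\alpha')|^8$ diverges. Integrating $|f_N|^8$ near any finite set of rational points then shows that $J_{4,2,2}(N)/N^8\to\infty$, as claimed in the Introduction.

\end{document}
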